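\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\bar h}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Rate of convergence to white noise for KPZ]{Integration by parts and the rate of convergence to white noise for KPZ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the KPZ equation on the line with bounded initial data, we show that the total variation distance between the slope at time $t$ and white noise, on a window of large length $L$, is of exact order $\min(1,Lt^{-2/3})$. For unbounded data we find the worst-case rate. The proofs combine Stein's method with an integration by parts formula for the whole Green's function.
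\end{abstract}
\maketitle

\section{Background}

The Kardar--Parisi--Zhang (KPZ) equation
\begin{equation}\label{KPZ}
\partial_t h=\tfrac12(\partial_xh)^2+\tfrac12\partial_x^2h+\xi,\qquad x\in\R,
\end{equation}
describes an interface driven by a space-time white noise $\xi$. We interpret it through $h=\log Z$, where $Z$ is the It\^o solution of
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi .
\end{equation}
The slope $u=\partial_xh$ solves the stochastic Burgers equation, which leaves spatial white noise invariant. KPZ scaling suggests much more. A solution started out of equilibrium should be indistinguishable from white noise on windows of length $L\ll t^{2/3}$, and only on those. We prove this in total variation and determine the size of the error. We first recall what is known.

\subsection{Invariance \cite{BG,FQ,GQ}}
Bertini and Giacomin proved invariance by approximating with an exclusion process, and Funaki and Quastel by a specially chosen mollification. Gu and Quastel \cite{GQ} gave a direct proof. They integrated by parts in $\xi$ and verified Stein's equation for $\langle f,u_t\rangle$. Their argument was adapted to the open equation in \cite{BL}.

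\subsection{Convergence on the line \cite{JRS,DS}}
Janjigian, Rassoul-Agha and Sepp\"al\"ainen proved locally uniform convergence to stationary solutions under slope conditions on the data. Together with the work of Dunlap and Sorensen, their results classify the invariant measures. They come without a rate. At a fixed time, the narrow wedge solution is locally comparable to Brownian motion \cite{QR,CH}. We know of no earlier rate of convergence in total variation for \eqref{KPZ} on the line.

\subsection{Bounded domains \cite{HM,GP,Par}}
On a circle or an interval, the equation is strong Feller and mixes exponentially fast. The proofs use the compactness of the domain. On the line the rate turns out to be polynomial.

\subsection{Zero temperature \cite{Pim,BBS,BF,TS}}
The KPZ fixed point converges locally to Brownian motion \cite{Pim}, and quantitative absolute continuity is proved in \cite{TS}. In exponential last passage percolation, increments on a window of length $\delta t^{2/3}$ can be coupled to agree exactly with stationary ones \cite{BBS}, outside an event of probability $\delta^{1/2}$ up to a logarithm \cite{BF}. At positive temperature, solutions driven by the same noise do not agree exactly. Moreover, the rate we find for bounded data is $\delta$ rather than $\delta^{1/2}$.

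\subsection{Integration by parts method}
The error term in the formula of \cite{GQ} is the probability that two polymers fail to coalesce. This interpretation was developed for the O'Connell--Yor polymer in \cite{RSZZ} and for the directed landscape in \cite{GQX}. The latter paper also expresses the density of shocks for flat data through the mean height. Proposition~\ref{p.coal} below is a positive temperature counterpart of that relation. For semi-infinite inverse-gamma polymers, the coalescence exponent was obtained up to logarithms in \cite{RSS}.

We extend the formula of \cite{GQ} to functions of the whole Green's function, using the exchange of paths from \cite{GQ,RSZZ}. The result has the form of the classical KMS condition \cite{GV} for Sklyanin's quadratic Poisson bracket, which is known to govern path counts in planar networks \cite{GSV}. The extension lets us integrate by parts against the coalescence probability itself. This is what yields sharp rates, with no logarithmic loss.

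\subsection*{Organization of the paper}
Section~\ref{s.main} states the results and reduces the upper bounds to a few propositions. Section~\ref{s.ibp} draws consequences from the integration by parts formula. Sections~\ref{s.coal} and~\ref{s.small} estimate coalescence probabilities. Section~\ref{s.stein} contains the Stein argument and the lower bounds. The last two sections prove a smoothing estimate and the formula itself.

\section{Main results}\label{s.main}

Let $Z_t(x,y)$ be the solution of \eqref{SHE} at $(t,x)$ started from $\delta_y$, so that $h(t,x)=\log\int Z_t(x,y)e^{h_0(y)}dy$. Let $B$ be a standard two-sided Brownian motion. We write $\TV_{t,L}(h_0)$ for the total variation distance between the laws of $h(t,\cdot)-h(t,0)$ and $B$ on $C[0,L]$. This is also the distance between $u_t$ and white noise on $(0,L)$. The constants $c,C\in(0,\infty)$ are universal and may change from line to line.

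\begin{theorem}\label{t.1}
Let $t,L\ge1$ and let $h_0$ be bounded and measurable. Then
\[
\TV_{t,L}(h_0)\le C\big(L+\|h_0\|_\infty^2\big)t^{-2/3}.
\]
If $\|h_0\|_\infty\le c\sqrt L$, then also $\TV_{t,L}(h_0)\ge c\min(1,Lt^{-2/3})$.
\end{theorem}

For flat data the distance is therefore of order $\min(1,Lt^{-2/3})$ for all $t,L\ge1$. To treat unbounded data, let $\theta\ge t^{-1/3}$ and let $\B_{t,\theta}$ be the set of measurable $h_0:\R\to[-\infty,\infty)$ with
\[
h_0(y)\le\theta^2t+\theta|y|\quad\text{on }\R,\qquad h_0(y)\ge-\theta^2t-\theta\quad\text{on }[-1,1].
\]

\begin{theorem}\label{t.2}
For $t,L\ge1$ and $\theta\ge t^{-1/3}$,
\[
c\min(1,\theta\sqrt L)\le\sup_{h_0\in\B_{t,\theta}}\TV_{t,L}(h_0)\le C\min(1,\theta\sqrt L).
\]
The upper bound with $\theta=t^{-1/3}$ also holds for the narrow wedge solution $\log Z_t(\cdot,0)$.
\end{theorem}

In particular, $\TV_{t,L}(h_0)\to0$ for every $L$ and every continuous $h_0$ with $h_0(y)=o(|y|)$. If $|h_0(y)|\le A(1+|y|^\gamma)$ with $0\le\gamma<1$, then
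\[
\TV_{t,L}(h_0)\le C_{A,\gamma}\sqrt L\;t^{-\min\{\frac13,\frac{1-\gamma}{2-\gamma}\}} .
\]

We use the following known facts, where $p_t$ is the heat kernel. The first two can be found in \cite{AJRS}. The third follows by integrating the lower tail bound of \cite[Theorem 1.1]{CG}.
\begin{itemize}
\item[(Z1)] The field $Z_t(x,y)/p_t(x-y)$ is continuous and positive. Its law is invariant under all shifts of $(x,y)\in\R^2$ and under $(x,y)\mapsto(-x,-y)$. Its moments of every real order are bounded on bounded time intervals. The flow preserves sublinear growth of $h$.
\item[(Z2)] $\det[Z_t(x_i,y_j)]>0$ whenever $x_1<\dots<x_n$ and $y_1<\dots<y_n$.
\item[(Z3)] $\E\log Z_t(0,0)\ge-t/24-Ct^{1/3}$ for $t\ge1$.
\end{itemize}

Fix $t>0$ and drop it from the notation. A \emph{polynomial} is a random variable $\int\prod_{k\le n}Z(x_k,y_k)\,\pi(dx,dy)$, where $\pi$ is a signed measure such that $\prod_kp_t(x_k-y_k)$ is $|\pi|$-integrable. A random variable is \emph{admissible} if it is a $C^1$ function of finitely many polynomials and, together with its gradient, grows at most polynomially. Here we also allow as arguments the reciprocals of positive polynomials that have all negative moments. Define
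\begin{equation}\label{e.br}
\{Z(x,y),Z(x',y')\}=\tfrac12\big[\sgn(x'-x)+\sgn(y'-y)\big]Z(x,y')Z(x',y).
\end{equation}
By (Z2),
\begin{equation}\label{e.br1}
|\{Z(x,y),Z(x',y')\}|\le Z(x,y)Z(x',y'),
\end{equation}
so the bracket extends to admissible variables by bilinearity and the chain rule. Let $H^w$ denote $H$ evaluated on the shifted kernel $Z(\cdot+w,\cdot+w)$. Everything rests on the next identity.

\begin{proposition}[Integration by parts for the Green's function]\label{p.ibp}
For admissible $H,W$ and $w_1<w_2$,
\[
\E\big[W(H^{w_2}-H^{w_1})\big]=\int_{w_1}^{w_2}\E\{H^w,W\}\,dw .
\]
\end{proposition}

For flat data, write $z(x)=\int Z(x,y)dy$, $\hb=\log z$ and $\rho_x(y)=Z(x,y)/z(x)$. Set
\[
S(x,x')=\iint\sgn(y'-y)\rho_x(y)\rho_{x'}(y')\,dy\,dy',\qquad\kappa_t(x)=\E S(0,x).
\]
For $x<x'$, $S(x,x')$ is the quenched probability that independent polymers from $x$ and $x'$ never meet, although we will only use the formula.

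\begin{proposition}\label{p.coal}
For $t\ge1$ and $x>0$, we have $c\min(1,xt^{-2/3})\le\kappa_t(x)\le Cxt^{-2/3}$.
\end{proposition}

To reach total variation, we use the last unit of time to smooth the test function. Fix $L\ge1$ and let $d(y)$ be the distance from $y$ to $I=[0,L]$. Put
\[
\|\psi\|_*=\sup_ye^{-d(y)}|\psi(y)|,\qquad
\Lambda_\gamma(g)=\int_{-1}^{L+1}\!\!\int_\R e^{-\gamma(x-y)^2+8|g(y)-g(x)|}\,dy\,dx .
\]
Let $F(g)$ be a smooth function of finitely many increments of $g$ in $I$, with bounded derivatives and $|F|\le1$. Let $G(g)=\E F(h(1,\cdot))$, where $h_0=g$.

\begin{proposition}\label{p.smooth}
There is a universal $K$ such that, for continuous $g$ with $\Lambda_{1/4}(g)<\infty$ and bounded $\psi_1,\psi_2$, the directional derivatives of $G$ satisfy
\begin{equation}\label{e.smooth}
\begin{aligned}
|\partial_{\psi_1}G(g)|&\le K\Lambda_{1/4}(g)\|\psi_1\|_*,\\
|\partial_{\psi_1}\partial_{\psi_2}G(g)|&\le K\Lambda_{1/4}(g)\|\psi_1\|_*\|\psi_2\|_* .
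\end{aligned}
\end{equation}
\end{proposition}

The point is that $K$ does not depend on $F$. With this estimate we prove the following.

\begin{proposition}\label{p.stein}
For $t\ge1$, $|\E G(\hb(t,\cdot))-\E G(B)|\le CLt^{-2/3}$. The same holds with $F$ in place of $G$ and a constant depending on $F$.
\end{proposition}

\begin{proposition}\label{p.comp}
There is a universal $t_0\ge1$ such that, for $t\ge t_0$,
\[
|\E G(h(t,\cdot))-\E G(\hb(t,\cdot))|\le
\begin{cases}CLt^{-2/3}&\text{if }\|h_0\|_\infty\le\sqrt L,\\ C\theta\sqrt L&\text{if }h_0\in\B_{t,\theta},\ \theta\le1.\end{cases}
\]
The second bound holds for the narrow wedge with $\theta=t^{-1/3}$.
\end{proposition}

The upper bounds now follow. By the Markov property, $\E F(h(t+1,\cdot))=\E G(h(t,\cdot))$. Letting $t\to\infty$ in both parts of Proposition~\ref{p.stein} gives
\begin{equation}\label{e.inv}
\E G(B)=\E F(B).
\end{equation}
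Hence $|\E F(h(t+1,\cdot))-\E F(B)|$ is at most the sum of the bounds in Propositions~\ref{p.stein} and~\ref{p.comp}, and its supremum over $F$ is $2\TV_{t+1,L}(h_0)$. For Theorem~\ref{t.1}, we first enlarge the window to length $\max(L,\|h_0\|^2_\infty)$. For Theorem~\ref{t.2}, we may assume $\theta\sqrt L\le\frac12$, and we use $\B_{t+1,\theta}\subset\B_{t,2\theta}$ and $Lt^{-2/3}\le C\theta\sqrt L$. For times up to $t_0+1$, both upper bounds are trivial.

\begin{remark}
The invariance of white noise is a consequence of the proof, not an input. Equation \eqref{e.inv} is invariance under the time one map. The law at any other time, starting from $B$, is then also fixed by the time one map, and it is carried by sublinear functions. By Theorem~\ref{t.2} it is the law of $B$, up to a height shift.
\end{remark}

\begin{remark}
Theorem~\ref{t.2} is sharp for the class $\B_{t,\theta}$, but not for each of its members, as Theorem~\ref{t.1} shows. We expect the rate $Lt^{-2/3}$ for the narrow wedge as well, but we do not prove it.
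\end{remark}

\section{Integration by parts}\label{s.ibp}

Write $\D_xW=\{\hb(x),W\}$. Since $\hb(0)^x=\hb(x)$, Proposition~\ref{p.ibp} gives
\begin{equation}\label{e.flat}
\E\big[W(\hb(x_2)-\hb(x_1))\big]=\int_{x_1}^{x_2}\E\,\D_xW\,dx .
\end{equation}
We will apply such identities to fractional powers of variables $X>0$ whose brackets are bounded by a multiple of $X$. This is justified by replacing $X$ with $X+\eps$ and letting $\eps\to0$. For an interval $J=[x,x']$, we write $S(J)=S(x,x')$.

\begin{lemma}\label{l.S}
$S$ is continuous and antisymmetric, and it is nondecreasing in its second argument. If $x_1<x_2<x_3$, then
\[
0<S(x_1,x_2)\le1,\qquad S(x_1,x_3)\le S(x_1,x_2)+S(x_2,x_3).
\]
For bounded $\varphi$, we have $|\int\varphi\rho_{x_2}-\int\varphi\rho_{x_1}|\le S(x_1,x_2)\osc\varphi$.
\end{lemma}

\begin{proof}
By Scheff\'e's lemma, $x\mapsto\rho_x$ is continuous in $L^1$. Antisymmetrizing gives
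\[
\begin{aligned}
S(x_1,x_2)&=\int_{y_1<y_2}\det[\rho_{x_i}(y_j)],\\
\int\varphi\rho_{x_2}-\int\varphi\rho_{x_1}&=\int_{y_1<y_2}(\varphi(y_2)-\varphi(y_1))\det[\rho_{x_i}(y_j)] .
\end{aligned}
\]
With (Z2), this proves positivity and the last claim. It also shows that $\rho_x$ is stochastically increasing in $x$, which gives the monotonicity of $S$. Finally, $\sgn(y_2-y_1)+\sgn(y_3-y_2)-\sgn(y_3-y_1)$ is the sign of the permutation that orders $y_1,y_2,y_3$. Hence
\[
S(x_1,x_2)+S(x_2,x_3)-S(x_1,x_3)=\int_{y_1<y_2<y_3}\det[\rho_{x_i}(y_j)]\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{l.DS}
We have
\begin{equation}\label{e.Dh}
\D_x\hb(x')=\tfrac12\big[\sgn(x'-x)-S(x,x')\big].
\end{equation}
If $x_1<x_2$ and $S=S(x_1,x_2)$, then $|\D_xS|\le2S$, and
\begin{equation}\label{e.push}
\D_xS\ge S\big(\tfrac12-S(x_1,x)\big)\ \ \text{for }x>x_2,\qquad
-\D_xS\ge S\big(\tfrac12-S(x,x_2)\big)\ \ \text{for }x<x_1.
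\end{equation}
\end{lemma}

\begin{proof}
Let $\varsigma_x(y)=\int\sgn(y-y')\rho_x(y')dy'$, so that $S(x,x')=\int\varsigma_x\rho_{x'}$. Integrating \eqref{e.br} in $y$ gives
\[
\D_xZ(x',y')=\tfrac12z(x')\rho_x(y')\big[\sgn(x'-x)+\varsigma_{x'}(y')\big].
\]
Integrating in $y'$ gives \eqref{e.Dh}. Next apply the same formula to
\[
z(x_1)z(x_2)S=\iint\sgn(y_2-y_1)Z(x_1,y_1)Z(x_2,y_2)\,dy_1dy_2 .
\]
The two terms containing $\int\rho_x\varsigma_{x_1}\varsigma_{x_2}$ cancel. With $e_i=\sgn(x_i-x)$, we are left with
\[
\D_xS=\tfrac12\big[e_1S(x,x_2)-e_2S(x,x_1)\big]-S\big[\D_x\hb(x_1)+\D_x\hb(x_2)\big].
\]
By Lemma~\ref{l.S}, the first term is at most $S/2$ in absolute value. Also $|\D_x\hb|\le\frac12$, so $|\D_xS|\le2S$. For $x>x_2$, the second term equals $S[1-\frac12S(x_1,x)-\frac12S(x_2,x)]$, which gives the first inequality in \eqref{e.push}. The other is symmetric.
\end{proof}

For unbounded data we need a similar bound for minors.

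\begin{lemma}\label{l.minor}
Let $\Delta=\det[Z(x_i,y_j)]_{i,j=1,2}$ with $x_1<x_2$ and $y_1<y_2$. If $x_0\ne x_1,x_2$ and $y_0\ne y_1,y_2$, then $|\{Z(x_0,y_0),\Delta\}|\le Z(x_0,y_0)\Delta$.
\end{lemma}

\begin{proof}
Write $Z_{ij}=Z(x_i,y_j)$ and $\Delta_{jk}=Z_{1j}Z_{2k}-Z_{1k}Z_{2j}$. Suppose first that $x_0<x_1$. Then \eqref{e.br} gives
\[
\{Z_{00},\Delta\}=\mathbf 1_{y_0<y_1}Z_{01}\Delta_{02}+\mathbf 1_{y_0<y_2}Z_{02}\Delta_{10}.
\]
If $y_j<y_k<y_l$, then $Z_{1k}\Delta_{jl}=Z_{1j}\Delta_{kl}+Z_{1l}\Delta_{jk}\ge Z_{1l}\Delta_{jk}$ and $Z_{0l}/Z_{0k}\le Z_{1l}/Z_{1k}$. Therefore $Z_{0l}\Delta_{jk}\le Z_{0k}\Delta_{jl}$. This settles the case $y_1<y_0<y_2$. If $y_0<y_1$, it shows that the bracket is nonnegative, and the bracket then equals $Z_{00}\Delta-\det[Z_{ij}]_{0\le i,j\le2}\le Z_{00}\Delta$. If $y_0>y_2$, the bracket vanishes.

By reflection and transposition, only the case $x_1<x_0<x_2$, $y_1<y_0<y_2$ remains. There
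\[
\frac{\{Z_{00},\Delta\}}{Z_{00}Z_{11}Z_{22}}=\Big(1-\frac{Z_{01}Z_{10}}{Z_{00}Z_{11}}\Big)-\Big(1-\frac{Z_{02}Z_{20}}{Z_{00}Z_{22}}\Big).
\]
By (Z2), these cross-ratios decrease as the rectangle grows. So both terms in parentheses lie in $[0,\Delta/(Z_{11}Z_{22})]$.
\end{proof}

The next lemma, a version of Herbst's argument, will be used repeatedly. It says that the increments of $\hb$ keep their Gaussian tails under certain changes of measure, however small the mean of the weight.

\begin{lemma}\label{l.tilt}
Suppose that $\omega\ge0$ and $|\D_x\omega|\le b\,\omega$ for all $x$. Then, for $\lambda>0$,
\[
\E\big[\omega e^{\lambda|\hb(x_2)-\hb(x_1)|}\big]\le2e^{(b\lambda+\lambda^2/2)|x_2-x_1|}\,\E\omega .
\]
In particular, if $b\le5$, then $\E[\omega\Lambda_{1/8}(\hb)]\le CL\,\E\omega$.
\end{lemma}

\begin{proof}
Let $Y=\hb(x_2)-\hb(x_1)$ with $x_1<x_2$. By \eqref{e.Dh}, $0\le\D_xY\le1$ for $x_1<x<x_2$. So \eqref{e.flat} with $W=\omega e^{\pm\lambda Y}$ gives
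\[
\tfrac{d}{d\lambda}\E[\omega e^{\pm\lambda Y}]\le(b+\lambda)(x_2-x_1)\E[\omega e^{\pm\lambda Y}].
\]
Now integrate in $\lambda$.
\end{proof}

\section{Proof of Proposition~\ref{p.coal}}\label{s.coal}

The idea is that failure to coalesce slows the growth of the mean height. This gives a bound on average in time, and monotonicity in time turns it into a bound at each time.

\begin{lemma}\label{l.energy}
There is a universal $\eps_0>0$ such that, for $t>0$ and $\eps\le\eps_0$,
\[
\E\hb(t,0)\le-\frac t{24}-c\int_0^t\frac{\kappa_s(\eps)}{\eps}\,ds .
\]
\end{lemma}

\begin{proof}
Fix a smooth even probability density that is positive exactly on $(-1,1)$, and let $\phi$ be its rescaling to $(-\eps,\eps)$. Put
\[
z_\phi=\phi*z,\qquad H=\log z_\phi,\qquad\mu(v)=\frac{\phi(v)z(v)}{z_\phi(0)},\qquad X(v,v')=\frac{z(v)z(v')}{z_\phi(0)^2}.
\]
We have $z_\phi''/z_\phi=H''+(H')^2$, and $\E H''=0$ by stationarity. So It\^o's formula gives
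\begin{equation}\label{e.ito}
\partial_t\E H(0)=\tfrac12\E H'(0)^2-\tfrac12\E\int\mu^2 .
\end{equation}
By Proposition~\ref{p.ibp} and \eqref{e.Dh},
\[
\begin{aligned}
\E H'(0)^2&=\E\{H(0),H'(0)\}\\
&=-\tfrac12\iint\phi(v)\phi'(v')\,\E\big[X(v,v')\big(\sgn(v'-v)-S(v,v')\big)\big]dv\,dv'.
\end{aligned}
\]
Call $I_1$ the part containing $\sgn$, and $I_2$ the part containing $S$.

Proposition~\ref{p.ibp} for the pair $z(0)$, $z(v)/z_\phi(0)^2$ shows that
\[
\partial_{v'}\E X(v,v')=\E\Big[X(v,v')\Big(\D_{v'}\hb(v)-2\int\mu(w)\D_{v'}\hb(w)\,dw\Big)\Big].
\]
Integrate $I_1$ by parts in $v'$ and use \eqref{e.Dh}. The result is
\[
\begin{aligned}
I_1={}&\E\int\mu^2+\tfrac12\E\iiint\mu(v)\mu(v')\mu(w)\sgn(v'-v)\big[\tfrac12\sgn(v-v')-\sgn(w-v')\big]\\
&+O(\kappa_t(2\eps)).
\end{aligned}
\]
For any probability density $\mu$, the triple integral equals $-\frac12+\frac13$. Hence
\[
I_1=\E\int\mu^2-\tfrac1{12}+O(\kappa_t(2\eps)).
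\]

For $I_2$, take $\omega=S(-\eps,\eps)$, $\lambda=\eps^{-1/2}$ and $|v|,|v'|\le\eps$. Jensen's inequality gives $e^{\lambda|\hb(v)-H(0)|}\le\int\phi(w)e^{\lambda|\hb(v)-\hb(w)|}dw$. By Lemma~\ref{l.tilt}, it follows that $\E[\omega|X(v,v')-1|]\le C\sqrt\eps\,\kappa_t(2\eps)$. Replacing $X$ by $1$ therefore changes $I_2$ by $O(\eps^{-1/2}\kappa_t(2\eps))$. Since $\kappa_t$ is odd and nondecreasing, what remains is
\[
\tfrac12\iint\phi(v)\phi'(v')\kappa_t(v'-v)\,dv\,dv'=-\tfrac12\int(\phi*\phi)\,d\kappa_t\le-c\,\frac{\kappa_t(\eps)}\eps .
\]
As $\kappa_t(2\eps)\le2\kappa_t(\eps)$, the errors are absorbed for small $\eps$. So \eqref{e.ito} is at most $-\frac1{24}-c\kappa_t(\eps)/\eps$. Finally, $H=0$ at time zero, and $\E\hb(t,0)\le\E H(0)$ by Jensen's inequality.
\end{proof}

By Jensen's inequality, $\hb(t,0)\ge\int_0^1\log Z_t(0,y)dy$. So (Z1), (Z3) and the lemma give, for $t\ge1$,
\begin{equation}\label{e.avg}
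\E\hb(t,0)\le-\frac t{24},\qquad\frac1t\int_0^t\frac{\kappa_s(\eps)}\eps\,ds\le Ct^{-2/3}.
\end{equation}

We now compare times $s<t$, restoring the time subscripts. Let $Z_{s,t}$ be the Green's function from time $s$ to time $t$, and let $q_x(v)=Z_{s,t}(x,v)z_s(v)/z_t(x)$. This is a probability density in $v$. The semigroup property gives, for $x>0$,
\[
S_t(0,x)=\int_{v<v'}\big[q_0(v)q_x(v')-q_0(v')q_x(v)\big]S_s(v,v')\,dv\,dv',
\]
and the determinant is nonnegative. Averaging the subadditivity of $S_s$ over the shifts of a grid of mesh $\eps$, we get
\[
S_s(v,v')\le\eps^{-1}\int_v^{v'}S_s(w,w+\eps)\,dw+S_s(v-\eps,v+\eps).
\]
The last term contributes $o(1)$ as $\eps\to0$, by bounded convergence. The integral of the determinant over $v<w<v'$ is $Q(x,w)-Q(0,w)$, where $Q(x,w)=\int_w^\infty q_x$. By stationarity,
\[
\begin{aligned}
\kappa_t(x)&\le\eps^{-1}\E\Big[S_s(0,\eps)\int\big(Q(x-w,0)-Q(-w,0)\big)dw\Big]+o(1)\\
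&\le x\,\frac{\kappa_s(\eps)}\eps+o(1),
\end{aligned}
\]
because $Q(\cdot,0)$ is nondecreasing with values in $[0,1]$. Average over $s\in(0,t)$, let $\eps\to0$ and use \eqref{e.avg}. This proves the upper bound in Proposition~\ref{p.coal}.

The lower bound uses an estimate that we also need for general data. Define
\[
r^\pm(x)=\frac1{Z(x,0)}\int_{\pm y>0}Z(x,y)e^{h_0(y)}dy,\qquad M^\pm(J)=\osc_J\log r^\pm .
\]
By (Z2), $r^+$ increases and $r^-$ decreases. Bars denote the same quantities for $h_0=0$, which belongs to every $\B_{t,\theta}$. Since $e^h=Z(\cdot,0)(r^++r^-)$,
\begin{equation}\label{e.osc}
\osc_J\big(\log Z(\cdot,0)-\hb\big)\le\sum_\pm\bar M^\pm(J),\qquad
\osc_J(h-\hb)\le\sum_\pm(M^\pm+\bar M^\pm)(J).
\end{equation}

\begin{lemma}\label{l.ratio}
Let $t\ge1$ and $h_0\in\B_{t,\theta}$. Then $\E M^\pm([-\ell,\ell])\le C\ell(\theta+\ell/t)$ for all $\ell>0$. If $\theta\le1$, then also $\E(|\log r^\pm(x)|-x^2/t)_+\le Ct$ for all $x$.
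\end{lemma}

\begin{proof}
By reflection it suffices to treat $r^+$. By (Z1), $\log r^+(x)$ has the law of
\[
\log\int_0^\infty Z(0,y)e^{h_0(y)+xy/t}dy-\log Z(0,0).
\]
Its mean $\Psi(x)$ is therefore convex in $x$. Again by (Z1), $\log\int Z(0,y)e^{\lambda y}dy$ has the law of $\lambda^2t/2+\hb(0)$. Taking $\lambda=\theta+x/t$, we see that the first term above is at most $2\theta^2t+x^2/t$ plus a copy of $\hb(0)$. By Jensen's inequality, it is at least
\[
-\theta^2t-\theta-|x|/t+\int_0^1\log Z(0,y)\,dy .
\]
The second claim follows, since $\E|\hb(0)|+\E|\log Z(0,0)|\le Ct$ by (Z3) and the first moment of $Z$. Using (Z3), \eqref{e.avg} and $\theta\ge t^{-1/3}$, we also get $|\Psi(x)|\le C(\theta^2t+x^2/t)$. Convexity then gives $|\Psi'(x)|\le C(\theta+|x|/t)$. As $\E M^+([-\ell,\ell])=\Psi(\ell)-\Psi(-\ell)$, the first claim follows.
\end{proof}

For $h_0=0$ and $\theta=t^{-1/3}$, this proof gives $\E\int_0^\infty y\rho_0(y)dy\le t\Psi'(0)\le Ct^{2/3}$. Hence, for $R$ a large universal multiple of $t^{2/3}$,
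\[
1-\kappa_t(R)=2\E\int_{y'<y}\rho_0(y)\rho_R(y')\le4\E\int_{|y|\ge R/2}\rho_0(y)\,dy\le\tfrac12 .
\]
By Lemma~\ref{l.S}, $\kappa_t(x)\ge\kappa_t(R)/\lceil R/x\rceil$. This completes the proof of Proposition~\ref{p.coal}.

\section{Small powers of the non-coalescence probability}\label{s.small}

We need to know that, outside an event of the right probability, $S$ is as small as $e^{-\sqrt L}$ on a window of length $L$. Set $T^\pm(J)=1-e^{-M^\pm(J)}$. If $J=[x_1,x_2]$, then
\begin{equation}\label{e.minor}
r^+(x_2)-r^+(x_1)=\int_0^\infty\frac{Z(x_1,0)Z(x_2,y)-Z(x_1,y)Z(x_2,0)}{Z(x_1,0)Z(x_2,0)}\,e^{h_0(y)}dy .
\end{equation}
So \eqref{e.br1} and Lemma~\ref{l.minor} give $|\D_xT^+|\le3T^+$, and likewise for $T^-$.

\begin{proposition}\label{p.small}
Let $t,\ell\ge1$, $J=[-\ell,\ell]$, $a\ge\ell^{-1/2}$ and $h_0\in\B_{t,\theta}$. Then
\[
\E S(J)^a\le C\ell t^{-2/3},\qquad\E T^\pm(J)^a\le C\theta\sqrt\ell .
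\]
\end{proposition}

\begin{proof}
In the first case, let $m(a)=\E S(J)^a$ and $\mathsf e(a)=a^{-2}t^{-2/3}$. In the second, let $m(a)=\E T^+(J)^a$ and $\mathsf e(a)=\theta/a$. The case of $T^-$ follows by reflection. We claim that, for $a\le\ell^{-1/2}$ and $N\ge1$,
\begin{equation}\label{e.rec}
m(a)\le Ce^{-cN}m(a/N)+C_N\,\mathsf e(a).
\end{equation}
Fix $N$ with $CN^2e^{-cN}\le\frac12$. Since $m\le1$ and $\mathsf e(a/N)\le N^2\mathsf e(a)$, iterating \eqref{e.rec} gives $m(a)\le C\mathsf e(a)$. This suffices, because $m$ is nonincreasing.

To prove \eqref{e.rec}, put
\[
R=N^2/a^2\ge\ell,\qquad f=\mathbf 1_{[\ell,\ell+R]}-\mathbf 1_{[-\ell-R,-\ell]},\qquad Y=\int f\,d\hb .
\]
Then $aR=N\sqrt R$ and $a/N=R^{-1/2}$. If $\omega\ge0$ and $|\D_x\omega|\le5R^{-1/2}\omega$, then Lemma~\ref{l.tilt} gives $\E[\omega e^{|Y|/\sqrt R}]\le C\E\omega$. Thus, for every $A>0$,
\begin{equation}\label{e.tail}
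\E\big[\omega(|Y|-A\sqrt R)_+\big]\le C\sqrt R\,e^{-A}\,\E\omega .
\end{equation}

\emph{First case.} Write $S=S(J)$. By \eqref{e.flat} and \eqref{e.push},
\[
\E[S^aY]\ge aR\,\E\big[S^a\big(1-2S(-\ell-R,\ell+R)\big)\big]\ge N\sqrt R\,\big(m(a)-2\kappa_t(4R)\big).
\]
On the other hand $S^a\le S^{a/N}$, so \eqref{e.tail} with $A=N/2$ gives
\[
\E[S^aY]\le\tfrac12N\sqrt R\,m(a)+C\sqrt R\,e^{-N/2}m(a/N).
\]
Together with Proposition~\ref{p.coal}, this proves \eqref{e.rec}.

\emph{Second case.} If $R>\theta t$, then $N\mathsf e(a)=\theta\sqrt R\ge1$ and \eqref{e.rec} is trivial. So assume $R\le\theta t$. Write $r=r^+$ and $T=T^+(J)$. Let $\Theta(x)=-\int_{-\infty}^xf$. This function is nonnegative, equals $R$ on $J$, and vanishes outside $[-\ell-R,\ell+R]$. Define
\[
V=\frac{r(\ell)-r(-\ell)}{r(-\ell-R)},\qquad W_a=\frac{V^a}{1+V^a},\qquad H=\int f(x)\log Z(x,0)\,dx .
\]
We apply Proposition~\ref{p.ibp} to $\log Z(x,0)$ and $W_a$ on $[0,\eps]$, integrate against $f$, divide by $\eps$ and let $\eps\downarrow0$.

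Consider first the right side. By \eqref{e.br}, as $w\downarrow0$,
\[
\{H^w,r(x')\}\longrightarrow\int f(x)r(x\wedge x')\,dx=\int_{-\infty}^{x'}\Theta\,dr .
\]
Hence $\{H^w,V\}\to RV$ and $\{H^w,W_a\}\to aRW_a(1-W_a)$. The latter convergence is bounded, by \eqref{e.minor} and Lemma~\ref{l.minor}.

On the left side, write
\[
H^\eps-H=\int f(x)\log\frac{Z(x+\eps,\eps)}{Z(x,\eps)}\,dx+\int\Theta(x)\,d_x\log\frac{Z(x,\eps)}{Z(x,0)} .
\]
The first term, divided by $\eps$, converges in $L^1$ to $\hat Y=\int f\,d\log Z(\cdot,0)$. The second is nonnegative by (Z2). By (Z1), its mean is $\eps t^{-1}\int\Theta\le3\eps\theta R$. Moreover $\E|\hat Y-Y|\le C\theta R$, by \eqref{e.osc} and Lemma~\ref{l.ratio}. Since $0\le W_a\le1$, we conclude that
\begin{equation}\label{e.nw}
N\sqrt R\;\E[W_a(1-W_a)]\le\E[W_a|Y|]+C\theta R .
\end{equation}

We have $W_a\le2W_{a/N}$, and $|\D_xV|\le5V$ by \eqref{e.minor}. So \eqref{e.tail} gives
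\[
\E[W_a|Y|]\le A\sqrt R\,\E W_a+C\sqrt R\,e^{-A}\,\E W_{a/N}.
\]
By Lemma~\ref{l.ratio}, the event $M^+([-\ell-R,\ell])\le1/a$ fails with probability at most $Ca\theta R\le C_N\mathsf e(a)$. On this event $T\le V\le e^{1/a}T$, and therefore
\[
(1+e)^{-2}T^a\le W_a(1-W_a),\qquad W_a\le eT^a,\qquad W_{a/N}\le eT^{a/N}.
\]
Insert these bounds in \eqref{e.nw}, with $A=N/(2e(1+e)^2)$. This yields \eqref{e.rec}.
\end{proof}

\section{Stein's method: proofs of Propositions~\ref{p.stein} and~\ref{p.comp} and of the lower bounds}\label{s.stein}

Throughout this section, $a=L^{-1/2}$ and $J_k=[-2^kL,2^kL]$. By Proposition~\ref{p.small},
\begin{equation}\label{e.k}
\E S(J_k)^a\le C2^kLt^{-2/3},\qquad\E T^\pm(J_k)^a\le C2^{k/2}\theta\sqrt L .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.stein}]
We use the Ornstein--Uhlenbeck form of Stein's method \cite{Bar}, with a cutoff. Since $F$ itself satisfies \eqref{e.smooth} with $K$ depending on $F$, one proof covers both claims.

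Let $n\ge2L$ be an integer. Divide $[-nL,nL]$ into cells $I_j$ of length $\delta=L/n$. Let $\Pi g$ be the linear interpolation of $g$ on this grid, extended by constants. Write $G(\Pi g)=\Gamma(y)$, where $y_j$ is $\delta^{-1/2}$ times the increment of $g$ over $I_j$. The function $\Gamma$ is smooth with bounded derivatives. Let $Y$ be the vector $y$ for $g=\hb$, and set $\D_i=\delta^{-1/2}\int_{I_i}\D_x\,dx$. By \eqref{e.flat} and \eqref{e.Dh},
\[
\E[WY_i]=\E\,\D_iW,\qquad\D_iY_j=\mathbf 1_{i=j}-A_{ij},
\]
where, for $I_j=[x_{j-1},x_j]$,
\[
A_{ij}=\frac1{2\delta}\int_{I_i}\big[S(x,x_j)-S(x,x_{j-1})\big]dx .
\]
Lemma~\ref{l.S} and telescoping give
\begin{equation}\label{e.A}
0\le A_{ij}\le S(I_j),\qquad\sum_{j:\,I_j\subset J_1}A_{ij}\le S(J_1).
\end{equation}

Let $\Gamma_s(y)=\E\,\Gamma(e^{-s}y+\sqrt{1-e^{-2s}}\,\zeta)$, with $\zeta$ a standard Gaussian vector. Put $w_j=\max_{I_j}e^{-d}$ and $\Lambda=\Lambda_{1/8}(\Pi\hb)$. The ramp that vanishes at the origin and rises by one across $I_j$ has $\|\cdot\|_*$ norm at most $w_j$. So \eqref{e.smooth} gives, at the point $Y$,
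\begin{equation}\label{e.der}
|\partial_i\Gamma_s|\le Ce^{-s}\sqrt\delta\,w_i\Lambda,\qquad|\partial_i\partial_j\Gamma_s|\le Ce^{-2s}\delta\,w_iw_j\Lambda .
\end{equation}
Since $|\Gamma|\le1$, Gaussian integration by parts also gives the Euclidean bound
\begin{equation}\label{e.grad}
|\nabla\Gamma_s|\le e^{-s}(1-e^{-2s})^{-1/2}.
\end{equation}
An increment of $\Pi\hb$ over $[x,y]$ is a convex combination of increments of $\hb$ over distances at most $|x-y|+2\delta$. By Jensen's inequality, the last bound of Lemma~\ref{l.tilt} thus holds for $\Lambda$ as well.

Write $S=S(J_1)$ and $\chi=\chi_0(S^a)$. Here $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[e^{-1},1]$. Then
\[
1-\chi\le4S^a,\qquad|\D_x\chi|\le CaS^a,\qquad\chi S\le e^{1-\sqrt L}S^a .
\]
We have $\Gamma(y)-\E\Gamma(\zeta)=\int_0^\infty(y\cdot\nabla-\Delta)\Gamma_s(y)\,ds$. Integrating by parts with $W=\chi\,\partial_i\Gamma_s(Y)$ gives
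\[
\E\big[\chi\,(\Gamma(Y)-\E\Gamma(\zeta))\big]=\int_0^\infty\E\Big[\sum_i\D_i\chi\,\partial_i\Gamma_s-\chi\sum_{i,j}A_{ij}\partial_i\partial_j\Gamma_s\Big]ds .
\]
Note that $\sum_i\delta w_i\le CL$, and that the cells outside $J_1$ contribute at most $Ce^{-L}$ to this sum.

In the first sum, we use Cauchy--Schwarz and \eqref{e.grad} for the cells in $J_1$, and \eqref{e.der} for the others. After integration in $s$, the total is at most
\[
Ca\sqrt L\,\E S^a+Ce^{-L}\E[S^a\Lambda]\le C\E S^a .
\]
By \eqref{e.A} and \eqref{e.der}, the second sum contributes at most
\[
\begin{aligned}
CL\Big(\E[\chi S\Lambda]+\sum_{I_j\not\subset J_1}w_j\E[S(I_j)\Lambda]\Big)
&\le CL^2\Big(e^{-\sqrt L}\,\E S^a+\sum_{I_j\not\subset J_1}w_j\kappa_t(\delta)\Big)\\
&\le C\E S^a+Ct^{-2/3}.
\end{aligned}
\]
Here we used Lemma~\ref{l.tilt} with $\omega=S^a$ and $\omega=S(I_j)$, and then Proposition~\ref{p.coal}. Removing $\chi$ costs at most $8\E S^a$. By \eqref{e.k},
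\[
|\E G(\Pi\hb)-\E G(\Pi B)|\le CLt^{-2/3},
\]
uniformly in $n$. Since $\hb$ and $B$ are continuous with sublinear growth, dominated convergence lets us send $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.comp}]
Let $\psi=h-\hb-(h(0)-\hb(0))$, all at time $t$. Let $\Omega$ be the event that $|\psi|\le10+d^2/100$ on $\R$. On $\Omega$, we have $\Lambda_{1/4}(\hb+\lambda\psi)\le C\Lambda_{1/8}(\hb)$ for $0\le\lambda\le1$, and the same holds for truncations of $\psi$. Integrating \eqref{e.smooth} in $\lambda$ and removing the truncation, we get on $\Omega$
\[
|G(h)-G(\hb)|\le C\min\big(1,\Lambda_{1/8}(\hb)\|\psi\|_*\big)\le C\big(\Lambda_{1/8}(\hb)\|\psi\|_*\big)^a .
\]
Also on $\Omega$,
\[
\|\psi\|_*\le C\sum_{k\ge1}(2^kL)^2e^{-(2^{k-1}-1)L}\min(1,\osc_{J_k}\psi).
\]
Suppose that $\min(1,\osc_{J_k}\psi)^a\le C\omega_k$, where $|\D_x\omega_k|\le3\omega_k$. By Lemma~\ref{l.tilt} and Jensen's inequality, $\E[\omega_k\Lambda_{1/8}(\hb)^a]\le(CL)^a\E\omega_k$. Since $L^a\le C$ and $aL\ge1$, it follows that
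\begin{equation}\label{e.comp}
|\E G(h)-\E G(\hb)|\le2\Pb(\Omega^c)+C\sum_{k\ge1}4^ke^{-2^{k-1}}\E\omega_k .
\end{equation}

Suppose first that $\alpha=\|h_0\|_\infty\le\sqrt L$. Since $e^{h(x)-\hb(x)}=\int e^{h_0}\rho_x$, Lemma~\ref{l.S} gives
\begin{equation}\label{e.bdd}
\osc_J\psi\le\min\big(2\alpha,(e^{2\alpha}-1)S(J)\big).
\end{equation}
As $e^{2\alpha a}\le e^2$, we may take $\omega_k=S(J_k)^a$. Outside $J_1$ we have $d\ge L$, so $|\psi|\le2\sqrt d\le10+d^2/100$ there. Thus $\Pb(\Omega^c)\le\Pb(\osc_{J_1}\psi>1)\le C\E\omega_1$. Now \eqref{e.k} and \eqref{e.comp} give the claim.

Next let $h_0\in\B_{t,\theta}$. By \eqref{e.osc} we may take $\omega_k=\sum_\pm(T^\pm(J_k)^a+\bar T^\pm(J_k)^a)$. For the narrow wedge we keep only the barred terms. By \eqref{e.k}, it remains to show that $\Pb(\Omega^c)\le C\theta\sqrt L$.

On $\Omega^c$, either $\osc_{J_1}\psi>1$, which has probability at most $C\E\omega_1$, or $\osc_{J_k}\psi>\ell^2/1600$ for some $k\ge2$, where $\ell=2^kL$. For $\ell\le t$, the first part of Lemma~\ref{l.ratio} bounds the probability of the latter event by $C(\theta/\ell+1/t)$. For $\ell>t$, the second part bounds $\osc_{J_k}\psi$ by $8\ell^2/t$ plus a nonnegative variable of mean at most $Ct$. If $t_0$ is large, the probability is then at most $Ct/\ell^2$. The sum over $k$ is at most $C(\theta+t^{-1}\log t)\le C\theta$.
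\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.1}]
Put $\epsilon=\min(1,Lt^{-2/3})$, $S=S(J_1)$ and $Y=(\hb(L)-\hb(0))/\sqrt L$. By \eqref{e.flat} and \eqref{e.Dh},
\begin{equation}\label{e.1d}
\E[Yf(Y)]=\E[f'(Y)(1-\eta)],\qquad\eta=\frac1{2L}\int_0^L\big[S(0,x)+S(x,L)\big]dx .
\end{equation}
Proposition~\ref{p.coal} gives $\E\eta\ge c\epsilon$. Since $0\le\eta\le S^a$, Lemma~\ref{l.tilt} and \eqref{e.k} give
\[
\E[\eta\,\mathbf 1_{|Y|>A}]\le e^{-A}\E[S^ae^{|Y|}]\le Ce^{-A}\epsilon .
\]
Choose a smooth, compactly supported $f$ with $|f'|\le1$ and $f(y)=y$ on $[-A,A]$. The function $\Phi(y)=f'(y)-yf(y)$ has mean zero under the standard Gaussian law. For a large universal $A$,
\[
\E\Phi(Y)=\E[f'(Y)\eta]\ge\E\eta-2\E[\eta\,\mathbf 1_{|Y|>A}]\ge c\epsilon .
\]
If $\alpha=\|h_0\|_\infty\le\sqrt L$, then \eqref{e.bdd} gives $\osc_I(h-\hb)\le C\alpha S^a$. Replacing $\hb$ by $h$ thus changes $\E\Phi(Y)$ by at most $C\alpha L^{-1/2}\epsilon$. When $\alpha L^{-1/2}$ is small, the lower bound survives. Since $\Phi$ is bounded, the claim follows.
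\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.2}]
Take $h_0(y)=\theta y$. Write $\tau=\TV_{t,L}(h_0)$ and $b=\theta\sqrt L$. By (Z1), $(h(L)-h(0))/\sqrt L$ has the law of $Y+b$, with $Y$ as above. The variable $Y$ is symmetric, and $\E Y^2\le1$ by \eqref{e.1d}. If $b\le1$, Theorem~\ref{t.1} gives
\[
\tau\ge\Pb(Y+b>0)-\tfrac12\ge\Pb(-b<Y<0)\ge cb-CLt^{-2/3}\ge cb-Cb^2 .
\]
This settles the case $b\le b_0$, for a small universal $b_0$. If $b>b_0$, couple $Y+b$ with a standard Gaussian so that they differ with probability at most $\tau$. Comparing means gives $b\le2\sqrt\tau+b\tau$, and so $\tau\ge c$.
\end{proof}

\section{Girsanov's theorem: proof of Proposition~\ref{p.smooth}}\label{s.girsanov}

As in proofs of the strong Feller property \cite{HM}, we cancel a perturbation of the data by a shift of the noise. On the line we can only afford to cancel it on $I$. We do so with a damping term that blows up on $\{1\}\times I$. For $0\le s<1$, set
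\[
U(s,x)=1-s+d(x)^2,\qquad\mathcal V=\frac8U\,\mathbf 1_{U\le1/2},\qquad\mathcal V_\eps=\mathcal V\,\mathbf 1_{s\le1-\eps}.
\]
On the support of $\mathcal V$, we have $s\ge\frac12$ and $d(x)\le1$. In this section, $Z(s,x)$ is the solution of \eqref{SHE} with data $e^g$. For bounded $\psi$, let $D$ solve
\[
\partial_sD=\tfrac12\partial_x^2D+(\xi-\mathcal V_\eps)D,\qquad D(0,\cdot)=\psi e^g .
\]
Then $D$ is linear in $\psi$, and $|D|\le\|\psi\|_\infty Z$ by the comparison principle.

\begin{lemma}\label{l.kill}
Suppose that $|\psi|\le e^{2d}$, and let $\lambda(x)=\int e^{-(x-y)^2/4+8|g(y)-g(x)|}dy$. On the support of $\mathcal V_\eps$,
\[
\|D(s,x)/Z(s,x)\|_{L^4}\le CU(s,x)\lambda(x)^{1/4}.
\]
For $x\in I$, $\|D(1,x)/Z(1,x)\|_{L^4}\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $\beta$ be a Brownian motion from $x$, with expectation $\mathbb E_x$. Put $U_v=U(s-v,\beta_v)$ and $\mathcal K_v=\int_0^v\mathcal V_\eps(s-v',\beta_{v'})dv'$. Since $(d^2)''\le2$ and $|(d^2)'|^2\le4U$, the drift of $U_v^4$ is at most $32U_v^3$. So if $(s,x)$ lies in the support of $\mathcal V_\eps$, then $U_v^4e^{-4\mathcal K_v}$ is a supermartingale until $U_v$ reaches $\frac12$. This happens by time $\frac12\le s$. Therefore
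\[
\mathbb E_xe^{-4\mathcal K_s}\le(2U(s,x))^4 .
\]
The bound is trivial where $U\ge\frac12$. Applying it at time $1-\eps$, we get $\mathbb E_xe^{-4\mathcal K_1}\le C\eps^4$ for $s=1$ and $x\in I$.

The moment formula of \cite{BC} writes $\E D(s,x)^8$ as an expectation over eight independent copies of $\beta$, weighted by the exponential of their intersection local times. These local times have all exponential moments. Two applications of Cauchy--Schwarz give
\[
\|D(s,x)\|_{L^8}\le C\big(\mathbb E_xe^{-4\mathcal K_s}\big)^{1/4}\Big(\int p_s(x-y)\psi(y)^4e^{4g(y)}dy\Big)^{1/4}.
\]
By Jensen's inequality and (Z1),
\[
\|Z(s,x)^{-1}\|_{L^8}\le C\Big(\int p_s(x-y)e^{-8g(y)}dy\Big)^{1/8}.
\]
We may subtract the constant $g(x)$ from $g$. We have $|\psi(y)|\le e^{2+2|x-y|}$, and $p_s(v)e^{16|v|}\le Ce^{-v^2/4}$ for $\frac12\le s\le1$. So each of the two factors involving $g$ is at most $C\lambda(x)^{1/8}$, and both claims follow.
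\end{proof}

Suppose that $\|\psi\|_\infty<1$. Then $Z+D$ is positive and solves \eqref{SHE} with data $(1+\psi)e^g$ and noise $\xi-k$, where $k=\mathcal V_\eps D/(Z+D)$. The field $k$ is adapted, bounded and compactly supported. By Girsanov's theorem,
\[
G(g+\log(1+\psi))=\E\Big[F\big(\log(Z+D)(1,\cdot)\big)\exp\Big(\int k\,d\xi-\tfrac12\iint k^2\Big)\Big].
\]
Let $\psi_1,\psi_2$ be bounded, with $\|\psi_i\|_*=1$. Take $\psi=e^{v_1\psi_1+v_2\psi_2}-1$ and differentiate at $v_1=v_2=0$. Let $D_1,D_2,D_3$ correspond to $\psi_1,\psi_2,\psi_1\psi_2$, and put $k_i=\mathcal V_\eps D_i/Z$. All three functions are bounded by $e^{2d}$, so Lemma~\ref{l.kill} applies to them.

A term in which a derivative falls on $F$ contains a factor $D_i(1,x)/Z(1,x)$ with $x\in I$. By the lemma, such terms vanish as $\eps\to0$. The remaining terms in $\partial_{\psi_1}G$ and $\partial_{\psi_1}\partial_{\psi_2}G$ are, respectively,
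\[
\E\Big[F\int k_1d\xi\Big],\qquad
\E\Big[F\Big(\int k_1d\xi\int k_2d\xi-\iint k_1k_2+\int\Big(k_3-\frac{2k_1D_2}{Z}\Big)d\xi\Big)\Big].
\]
Since $\mathcal V_\eps U\le8$ and $\lambda\ge c$, the lemma gives
\[
\E\iint k_i^2+\E\iint(k_1D_2/Z)^2\le C\int_{-1}^{L+1}\lambda(x)\,dx=C\Lambda_{1/4}(g),
\]
uniformly in $\eps$. Now \eqref{e.smooth} follows from $|F|\le1$, It\^o's isometry and $\Lambda_{1/4}\ge c$.

\section{Gaussian integration by parts: proof of Proposition~\ref{p.ibp}}\label{s.gauss}

The identity holds exactly for the O'Connell--Yor polymer, and we pass to the limit. Let $B_1,\dots,B_n$ be independent two-sided Brownian motions, and define
\[
\mathcal Z_n(x,y)=\int_{y=v_0<v_1<\dots<v_n=x}\exp\Big(\sum_{k=1}^n\big(B_k(v_k)-B_k(v_{k-1})\big)\Big)dv_1\cdots dv_{n-1}.
\]
By \cite[Theorem 3.9]{GRSS} and Brownian scaling, there are deterministic $C_n,\lambda_n,c_n$ such that
\[
C_ne^{\lambda_n(x-y)}\mathcal Z_n(x+c_n,y)\longrightarrow Z_t(x,y)
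\]
in finite-dimensional distributions. This rescaling commutes with translations and preserves the form of \eqref{e.br}.

Let $H,W$ be smooth, compactly supported functions of finitely many values of $\mathcal Z_n$. Translating the kernel amounts to translating all the $B_k$. The derivative $\nabla_kH$ with respect to $B_k$ is a finite signed measure of total mass zero. First replace each $B_k$ by its convolution with an even mollifier. Then
\[
\partial_wH^w=\sum_k\int B_k'(v)\,\nabla_kH^w(dv).
\]
For a measure $\nu$ of mass zero, the covariance of $B_k'(v)$ and $\int B_k\,d\nu$ is $\int\mathsf a(v'-v)\nu(dv')$. Here $\mathsf a$ is odd, and it tends boundedly to $\frac12\sgn$ as the mollification is removed. Gaussian integration by parts gives
\[
\E[W\partial_wH^w]=\sum_k\E\iint\mathsf a(v'-v)\big[\nabla_kH^w(dv)\nabla_kW(dv')+W\,\nabla_k^2H^w(dv,dv')\big].
\]
The last term vanishes, because $\nabla_k^2H^w$ is symmetric and $\mathsf a$ is odd. Integrate in $w$ and remove the mollification. We obtain the identity of Proposition~\ref{p.ibp} for $\mathcal Z_n$, with the bracket
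\[
\{H,W\}=\tfrac12\sum_k\iint\sgn(v'-v)\,\nabla_kH(dv)\nabla_kW(dv').
\]

We check that this bracket is given by \eqref{e.br}. Take $H=\mathcal Z_n(x,y)$ and $W=\mathcal Z_n(x',y')$. We may assume that the endpoints are distinct, since this excludes only finitely many $w$. The bracket is an integral over pairs of paths $v,v'$. Put $e_k=\sgn(v_k'-v_k)$. Level $k$ contributes the weight of the pair multiplied by
\[
\tfrac12\big[e_k+e_{k-1}-\sgn(v'_{k-1}-v_k)-\sgn(v_k'-v_{k-1})\big].
\]
This factor is $\frac12(e_k+e_{k-1})$ if the intervals $(v_{k-1},v_k)$ and $(v'_{k-1},v'_k)$ overlap, and it is zero otherwise.

On the set where they overlap, exchange $v_j$ and $v_j'$ for all $j<k$. This is a weight-preserving bijection onto the pairs that overlap at level $k$ and have endpoints $(x,y')$ and $(x',y)$. In the new variables the factor is $\frac12(e_k-e_{k-1})$. This vanishes for pairs that do not overlap at level $k$, so the restriction can be dropped. The sum over $k$ now telescopes to
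\[
\tfrac12(e_n-e_0)=\tfrac12\big[\sgn(x'-x)+\sgn(y'-y)\big],
\]
which is \eqref{e.br}.

The kernel $\mathcal Z_n$ is a composition of totally nonnegative kernels, so it satisfies \eqref{e.br1}. For each $w$, the bracket $\{H^w,W\}$ is therefore a continuous function of finitely many values of the kernel, bounded uniformly in $w$ and $n$. Letting $n\to\infty$ proves the proposition when $H,W$ are smooth, compactly supported functions of finitely many values of $Z$.

Finally, write each polynomial as an average with respect to the probability measure proportional to $\prod_kp_t(x_k-y_k)|\pi|(dx,dy)$. Replace it by an empirical average over independent samples, using independent samples for $H$ and $W$. By (Z1), \eqref{e.br1} and the law of large numbers, the polynomials and their brackets converge in every $L^p$, uniformly in $w$. This gives the identity for smooth, compactly supported functions of polynomials. A cutoff and the moment bounds extend it to all admissible variables.

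\end{document}
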